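\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Homeo}{Homeo}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}

\title{Hyperbolic groups with a unique action on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that infinitely many closed hyperbolic $3$-manifold groups have exactly one action on the real line without global fixed points, up to semi-conjugacy. They come from Dehn fillings of once-punctured torus bundles, and include the $n$-surgeries on the figure-eight knot for $|n|\geq 5$. We deduce a complete list of their left-orders, and show that all their positive cones are coarsely connected. Thus non-elementary hyperbolic groups can have the Prieto property. For the figure-eight surgeries we also classify the actions on the circle: up to semi-conjugacy, those without finite orbits are finite covers of a single action. As an application, these manifolds carry exactly two pseudo-Anosov flows. Finally, we observe that the Hucha property is not inherited by finite index subgroups.
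\end{abstract}

\section{Introduction}

A {\it left-order} on a group $G$ is a total order preserved by left multiplication. It is determined by its {\it positive cone}, the set of elements larger than the identity. Alonso, Antol\'in, Brum and Rivas \cite{AABR} studied positive cones as subsets of the Cayley graph. They call a finitely generated left-orderable group {\it Prieto} if every positive cone is coarsely connected, and {\it Hucha} if none is. Among hyperbolic groups, they showed that non-abelian free and surface groups are Hucha, and that fibered groups have some connected positive cones. None of their examples of Prieto groups is non-elementary hyperbolic.

To prove a statement about all the left-orders of a group, one has to control all its actions on the line. For higher rank lattices there are rigidity theorems that do this, due to Ghys \cite{Ghys99} for the circle and to Deroin and Hurtado \cite{DH} for the line. Some closed hyperbolic $3$-manifold groups have no action on the line at all \cite{RSS,CD}. When a hyperbolic group does act, the familiar picture is that of free and surface groups, which have uncountably many actions. We will see that the opposite extreme occurs, and that it occurs for some of the best known lattices in $\mathrm{PSL}_2(\mathbb C)$.

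We need some notation. Let $F$ be the free group on $a,b$ and let $\lambda=a^{-1}b^{-1}ab$. The automorphisms
$$L\colon (a,b)\mapsto (a,ab),\qquad R\colon (a,b)\mapsto (ba,b)$$
both fix $\lambda$.

\begin{defi}\label{def:groups}
Let $W=X_1\cdots X_N$ be a composition of automorphisms $X_i\in\{L,R\}$ in which both $L$ and $R$ appear, and let $n$ be a non-zero integer. We set
$$\Gamma_W=\gen{F,\mu\mid \mu f\mu^{-1}=W(f),\ f\in F},\qquad G_{W,n}=\gen{\Gamma_W\mid \lambda=\mu^n}.$$
\end{defi}

The groups $\Gamma_W$ are the fundamental groups of the orientable once-punctured torus bundles whose monodromy has trace larger than $2$, and $G_{W,n}$ is the fundamental group of a Dehn filling $M_{W,n}$. By the work of Thurston \cite{ThNotes}, for each $W$ all but finitely many $M_{W,n}$ are hyperbolic. When $W=RL$, the manifold $M_{W,n}$ is the $n$-surgery on the figure-eight knot, which is hyperbolic for $|n|\geq5$.

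Each $M_{W,n}$ carries an Anosov flow, and Fenley \cite{Fen94} showed that the lifted weak stable foliation has leaf space $\R$. We denote by $\rho$ the resulting action of $G_{W,n}$ on the line, and we call it the {\it Anosov action}. Throughout, actions are by orientation-preserving homeomorphisms. Our main result says that there is nothing besides $\rho$.

\begin{thm}\label{thm:line}
Let $\sigma$ be an action of $G_{W,n}$ on $\R$ without global fixed points. Then $\sigma$ is semi-conjugate to $\rho$: there is a continuous monotone surjection $\phi\colon\R\to\R$ such that $\phi\circ\sigma(g)=\rho(g)\circ \phi$ for all $g\in G_{W,n}$.
\end{thm}

No regularity is assumed on $\sigma$, and $\phi$ may reverse the orientation. Since $\rho$ is faithful, every homomorphism from $G_{W,n}$ to a left-orderable group is trivial or injective. We also obtain all the positive cones, together with their geometry.

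\begin{thm}\label{thm:cones}
The positive cones of $G=G_{W,n}$ are exactly the sets
$$\{g\in G\mid \varepsilon(\rho(g)x-x)>0\}\cup P_x,$$
where $x\in\R$, $\varepsilon=\pm1$, and $P_x$ is a positive cone of the stabilizer of $x$, which is trivial or infinite cyclic. All of them are coarsely connected. In particular, there are non-elementary hyperbolic groups with the Prieto property.
\end{thm}

Actions on the circle are harder to control, because they need not lift to the line. For the figure-eight knot we get around this by applying Theorem \ref{thm:line} to the monodromy $W^n$. The centralizer of $\rho$ in $\Homeo_+(\R)$ is generated by a homeomorphism $\tau$ without fixed points (Lemma \ref{lem:tau}). Given integers $K\geq1$ and $m$ such that $K$ divides $mn$, let $\rho_{K,m}$ be the action of $G_{W,n}$ on the circle $\R/\gen{\tau^K}$ given by
$$a\mapsto\rho(a),\qquad b\mapsto\rho(b),\qquad \mu\mapsto\rho(\mu)\tau^m.$$
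It is a $K$-fold cover of $\rho_{1,0}$.

\begin{thm}\label{thm:circle}
Let $G$ be the fundamental group of the $n$-surgery on the figure-eight knot, $n\neq0$. Every action of $G$ on the circle either has a finite orbit or is semi-conjugate to some $\rho_{K,m}$.
\end{thm}

A pseudo-Anosov flow can be recovered from an action on a circle \cite{BFM,BBM}. This leads to the following, where Anosov flows count as pseudo-Anosov and orbit equivalences may reverse the direction of the flow.

\begin{cor}\label{cor:flows}
For $|n|\geq5$, the $n$-surgery on the figure-eight knot carries exactly two pseudo-Anosov flows up to orbit equivalence.
\end{cor}

Let us compare with earlier work. The closest result is due to Bowden and Mann \cite{BM}. They proved that the circle action of a skew Anosov flow, such as $\rho_{1,0}$, is rigid under deformations. This gives no information on the other components of the space of actions. Uniqueness among all actions was known for the $(2,3,7)$ triangle group acting on the circle, see Calegari \cite{Cal06}. That example corresponds to the Seifert fibered surgeries $n=\pm1$ in Theorem \ref{thm:circle}. As far as we know, the left-orders had not been classified for any left-orderable non-elementary hyperbolic group, and the circle actions had not been classified for any lattice of $\mathrm{PSL}_2(\mathbb C)$ that acts faithfully. Regarding Corollary \ref{cor:flows}, Yu \cite{Yu} proved that these manifolds have a unique Anosov flow, and we use his theorem.

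\begin{rem}
This rigidity disappears in finite covers. By Agol's theorem \cite{Agol}, a closed hyperbolic $3$-manifold group has a finite index subgroup that maps onto a non-abelian free group.
\end{rem}

The proof of Theorem \ref{thm:line} is elementary, and Anosov flows are only needed to know that an action exists. It has three steps. First, $\mu$ has fixed points in every action (Proposition \ref{prop:fixed}). For the figure-eight knot, a closely related restriction on boundary-cofinal orders was found by Clay and Lu \cite{CL}. Second, for $n>0$ every element of $G_{W,n}$ or its inverse is a positive word in $a,b,\mu,\mu^{-1}$ (Proposition \ref{prop:total}). This is an algebraic form of Fenley's theorem, and its proof is modelled on the computation of holonomies after surgery in \cite{Fen94,BI}. Third, in a minimal action $a$ and $b$ move some fixed point of $\mu$ in the same direction, so the order of its orbit is completely determined. Comparing the signs of $a$ and $b$ at a fixed point of the monodromy is an idea that was used to rule out actions in \cite{RSS,RS}.

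We also answer a question left open in \cite[Section 4.1]{AABR}.

\begin{prop}\label{prop:hucha}
There is a Hucha group with an index two subgroup that is not Hucha.
\end{prop}

Section \ref{sec:basics} collects the background. The first two steps of the proof take up Sections \ref{sec:fixed} and \ref{sec:monoid}. Theorems \ref{thm:line} and \ref{thm:cones} are proved in Section \ref{sec:line}, and Theorem \ref{thm:circle} and its corollary in Section \ref{sec:circle}. Section \ref{sec:hucha} is independent of the rest and contains the proof of Proposition \ref{prop:hucha}.

\section{Notation and basic facts}\label{sec:basics}

\subsection{Actions on the line}

When the action is clear we write $gx$ for the image of $x$ under $g$. An action is {\it minimal} if all its orbits are dense. We use two standard facts, see \cite{GOD}.

First, every positive cone $P$ of a non-trivial countable group has a {\it dynamical realization}. This is an action on $\R$ without global fixed points in which $P=\{g\mid g0>0\}$.

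Second, suppose that a finitely generated group with finite abelianization acts on $\R$ without global fixed points. Then there is a unique minimal non-empty closed invariant set, and collapsing its gaps gives a semi-conjugacy onto a minimal action. (A closed discrete orbit would give a homomorphism onto $\Z$.)

\begin{lem}\label{lem:orbit}
Let $\sigma,\sigma'$ be minimal actions of $G$ on $\R$ and let $x,x'\in\R$. Suppose that $\sigma(g)x-x$ and $\sigma'(g)x'-x'$ have the same sign, in $\{-,0,+\}$, for all $g\in G$. Then an increasing homeomorphism sending $x$ to $x'$ conjugates $\sigma$ to $\sigma'$.
\end{lem}
\begin{proof}
The map $\sigma(g)x\mapsto\sigma'(g)x'$ is a well-defined, equivariant, increasing bijection between dense subsets of $\R$. Hence it extends to a homeomorphism.
\end{proof}

\begin{lem}\label{lem:centralizer}
If a group with finite abelianization acts minimally on $\R$, then its centralizer $Z$ in $\Homeo_+(\R)$ acts freely and is cyclic.
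\end{lem}
\begin{proof}
The fixed set of an element of $Z$ is closed and invariant, so $Z$ acts freely. Suppose that $Z$ is not cyclic. By H\"older's theorem it is semi-conjugate to a dense group of translations, and it has a unique minimal set. This set is invariant under the given group, so it is $\R$, and the semi-conjugacy is a conjugacy. The given group then commutes with a dense group of translations, so it acts by translations. As its abelianization is finite it acts trivially, a contradiction.
\end{proof}

\subsection{The groups $G_{W,n}$}

Let $A$ be the automorphism of $\Z^2=F/[F,F]$ induced by $W$. Its matrix has determinant $1$ and positive entries, so its eigenvalues are irrational numbers $\theta>1$ and $\theta^{-1}$. In particular, $G_{W,n}$ has finite abelianization. Both $W(a)$ and $W(b)$ are positive words that involve both letters. Note also that $ab=ba\lambda$, and that $\mu$ commutes with $\lambda$.

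\begin{lem}\label{lem:symmetries}
There are isomorphisms as follows.
\begin{enumerate}
\item $G_{VU,n}\to G_{UV,n}$ with $\mu\mapsto\mu$, whenever $W=UV$ for words $U,V$ in $L,R$.
\item $G_{\overline W,-n}\to G_{W,n}$ with $\mu\mapsto\mu$, where $\overline W$ is obtained by exchanging $L$ and $R$.
\item $G_{W^*,n}\to G_{W,n}$ with $a\mapsto a^{-1}$, $b\mapsto b\lambda^{-1}$ and $\mu\mapsto\mu^{-1}$, where $W^*=X_N\cdots X_1$.
\end{enumerate}
\end{lem}
\begin{proof}
For 1, apply $U$ to $F$. For 2, exchange $a$ and $b$, which inverts $\lambda$. For 3, let $E\in\Aut(F)$ send $a$ to $a^{-1}$ and $b$ to $a^{-1}ba=b\lambda^{-1}$. Evaluating on $a$ and $b$ gives $EL=L^{-1}E$ and $ER=R^{-1}E$, and hence $EW^*=W^{-1}E$. Moreover $E(\lambda)=\lambda^{-1}$.
\end{proof}

\subsection{The Anosov action}

We need the following consequence of the work of Fenley and Barbot.

\begin{thm}[\cite{Fen94,Barbot}]\label{thm:fenley}
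The group $G_{W,n}$ has a minimal action $\rho$ on $\R$ in which each point stabilizer is trivial or infinite cyclic. In the second case, the point is attracting or repelling for a generator of the stabilizer.
\end{thm}

Let us explain how this is read off from the literature. The complement of the orbit of the origin in the suspension flow of $A$ has fundamental group $\Gamma_W$. The meridian of this orbit is $\lambda$, and its weak stable leaf determines a parallel $\mu_0\in\mu\gen\lambda$. For $n\neq0$, Dehn--Goodman--Fried surgery gives a transitive Anosov flow on the filling of slope $\lambda\mu_0^{-n}$, and this flow is $\R$-covered \cite{Fen94}; see also \cite[Sections 1.1 and 1.2]{BI}. Its weak stable foliation is co-orientable because $\theta>0$. The leaves are dense, and each is a plane or an annulus with hyperbolic holonomy. This gives the properties in the statement.

It remains to check that $\mu_0=\mu$. Give the punctured torus a hyperbolic metric of finite area, and remove from its circle at infinity the fixed point of $\lambda$. On the resulting line $\lambda$ acts freely and commutes with $\mu_0$, while $\mu_0$ fixes the endpoints of the separatrices issuing from the removed point. So $\mu_0$ is the only element of $\mu\gen\lambda$ with a fixed point on this line. Now let $c\in\{a,b\}$ be the letter fixed by $X_1$. The word $W(c)$ begins with $c$, so $W$ fixes the infinite positive word $\lim_k W^k(c)$, which is different from $\lambda^{\pm\infty}$. Hence $\mu=\mu_0$.

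\section{Fixed points of the monodromy}\label{sec:fixed}

In this section we carry out the first step of the proof.

\begin{prop}\label{prop:fixed}
In every action of $G_{W,n}$ on $\R$, the set $\Fix(\mu)$ is unbounded above and below.
\end{prop}

We will trap certain elements between conjugates of $\mu$. Identify $F$ with its group of inner automorphisms, so that $XfX^{-1}=X(f)$ for $X\in\Aut(F)$ and $f\in F$. Since $A$ has infinite order, $\Gamma_W$ is then the subgroup of $\Aut(F)$ generated by $F$ and $\mu=W$. Put
$$L'=a^{-1}L=La^{-1},\qquad R'=b^{-1}R=Rb^{-1}.$$
Thus $L'\colon(a,b)\mapsto(a,ba)$ and $R'\colon(a,b)\mapsto(ab,b)$. The automorphisms $L,L',R,R'$ are the elementary Sturmian morphisms \cite[Chapter 2]{Lothaire}. Let
$$T=\{Y_1\cdots Y_N\mid Y_i\in\{X_i,X_i'\}\}\subseteq F\mu .$$
We write $\mu_g=g\mu g^{-1}$, and $\{f,g\}^*$ for the monoid generated by $f$ and $g$.

\begin{lem}\label{lem:sandwich}
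Every $t\in T$ satisfies
$$\mu\in\{a,b\}^*\,t,\qquad t\in\{a,b\}^*\mu_{ab},\qquad t\in\mu_b\{a,b^{-1}\}^*,\qquad t\in\mu_a\{a^{-1},b\}^*.$$
Moreover, $\mu_{ab}=X_1'\cdots X_N'$.
\end{lem}
\begin{proof}
The element $a$ commutes with $L$ and $L'$, and $aRa^{-1}=aR(a)^{-1}R=R'$. In the same way, $b$ commutes with $R$ and $R'$, and $bLb^{-1}=L'$. So $\mu_a$ is obtained from $X_1\cdots X_N$ by priming every $R$, $\mu_b$ by priming every $L$, and $\mu_{ab}$ by priming every letter.

Let $t=Y_1\cdots Y_N$. For each $i$ we have $X_i\in\{a,b\}^*Y_i$ and $Y_i\in\{a,b\}^*X_i'$. The four morphisms map $\{a,b\}^*$ into itself, so the rule $Xf=X(f)X$ lets us collect the extra factors on the left. This gives the first two claims.

The inverses of the four morphisms map $\{a,b^{-1}\}^*$ into itself, and likewise $\{a^{-1},b\}^*$, because
$$L^{-1}(b)=a^{-1}b,\quad L'^{-1}(b)=ba^{-1},\quad R^{-1}(a)=b^{-1}a,\quad R'^{-1}(a)=ab^{-1}.$$
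We pass from $\mu_b$ to $t$ by replacing some factors $L'$ by $L'a$ and some factors $R$ by $Rb^{-1}$. We pass from $\mu_a$ to $t$ by replacing some factors $L$ by $La^{-1}$ and some factors $R'$ by $R'b$. Collecting the extra factors on the right with the rule $fX=X\,X^{-1}(f)$ gives the other two claims.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fixed}]
By Lemma \ref{lem:symmetries} we can assume that $n>0$ and $X_1=R$. By symmetry it suffices to show that $\Fix(\mu)$ is unbounded above. Suppose it is not. Let $\prec$ be the one of the orders $<$ and $>$ for which $x\prec\mu x$ for all $x$ near $+\infty$, and let
$$\Omega=\{g\in G_{W,n}\mid x\prec gx\text{ for all $x$ near $+\infty$}\}.$$
This is a conjugation-invariant subsemigroup that contains $\mu$ and does not contain $1$.

We claim that each $t\in T$ represents an element of $\Omega$. By Lemma \ref{lem:sandwich} we can write
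$$t=u_1^{-1}\mu=u_2\mu_{ab}=\mu_bu_3=\mu_au_4,$$
with $u_1,u_2\in\{a,b\}^*$, $u_3\in\{a,b^{-1}\}^*$ and $u_4\in\{a^{-1},b\}^*$. Take $x$ near $+\infty$. There are four cases.
\begin{itemize}
\item If $ax\preceq x$ and $bx\preceq x$, then $t^{-1}x=\mu^{-1}u_1x\preceq\mu^{-1}x\prec x$.
\item If $ax\succeq x$ and $bx\succeq x$, then $t^{-1}x=\mu_{ab}^{-1}u_2^{-1}x\preceq\mu_{ab}^{-1}x\prec x$.
\item If $ax\succeq x$ and $bx\preceq x$, then $tx=\mu_bu_3x\succeq\mu_bx\succ x$.
\item If $ax\preceq x$ and $bx\succeq x$, then $tx=\mu_au_4x\succeq\mu_ax\succ x$.
\end{itemize}
In all of them $x\prec tx$, which proves the claim.

In particular, $\Omega$ contains $R'X_2\cdots X_N=b^{-1}\mu$ and $RX_2'\cdots X_N'=b\mu_{ab}$. Put $b'=a^{-1}ba=b\lambda^{-1}$. Since $\mu_{ab}=\mu_{ba}$, we have $(ba)^{-1}(b\mu_{ab})(ba)=b'\mu$. So $\mu b^{-1}$ and $b'\mu$ lie in $\Omega$. Using the relation $\lambda=\mu^n$ we get
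$$b=(b'\mu)\mu^{n-1}\in\Omega\qquad\text{and}\qquad b'^{-1}=\mu^{n-1}(\mu b^{-1})\in\Omega.$$
But $b'^{-1}$ is conjugate to $b^{-1}$, so $1\in\Omega$, a contradiction.
\end{proof}

\section{A monoid that covers half of the group}\label{sec:monoid}

In this section $n>0$ and $G=G_{W,n}$. Let $S\subseteq G$ be the monoid generated by $a,b,\mu$ and $\mu^{-1}$. Our goal is the following.

\begin{prop}\label{prop:total}
$G=S\cup S^{-1}$.
\end{prop}

We will represent elements of $S$ by lattice paths that follow an expanding line of $A$. When the line is pushed across a lattice point, the element changes by a factor $\lambda^{\pm1}$. In $G$ this factor is a power of $\mu$, and it can be absorbed by shortening the path.

\subsection{Paths in strips}

Extend the sequence $X_j$ to all $j\in\Z$ with period $N$. Define $\Phi_j\in\Aut(F)$ by $\Phi_0=1$ and $\Phi_j=\Phi_{j-1}X_j$, and put $a_j=\Phi_j(a)$, $b_j=\Phi_j(b)$. Then
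\begin{equation}\label{eq:recursion}
(a_j,b_j)=\begin{cases}(a_{j-1},\,a_{j-1}b_{j-1})&\text{if }X_j=L,\\ (b_{j-1}a_{j-1},\,b_{j-1})&\text{if }X_j=R.\end{cases}
\end{equation}
Moreover $a_jb_j=b_ja_j\lambda$, and conjugation by $\mu$ sends $(a_j,b_j)$ to $(a_{j+N},b_{j+N})$. For large $k$, both $a_j$ and $b_j$ are positive words in $\mu^{-k}a\mu^k$ and $\mu^{-k}b\mu^k$. Hence they represent elements of $S$.

Let $\alpha_j,\beta_j\in\Z^2$ be the classes of $a_j,b_j$. Choose linear forms $v$ and $h$ on $\R^2$, thought of as vertical and horizontal coordinates, with $v\circ A=\theta v$ and $h\circ A=\theta^{-1}h$. Both are injective on $\Z^2$. By the Perron--Frobenius theorem, their signs can be chosen so that
\begin{equation}\label{eq:signs}
v(\alpha_j)>0,\qquad v(\beta_j)>0,\qquad h(\alpha_j)<0<h(\beta_j)
\end{equation}
holds for $j=0$, and hence for all multiples of $N$. By \eqref{eq:recursion}, the inequalities for $v$ pass from $j-1$ to $j$, and those for $h$ pass from $j$ to $j-1$. So \eqref{eq:signs} holds for all $j$. Note that $|h(\alpha_j)|$ and $|h(\beta_j)|$ tend to infinity as $j\to-\infty$.

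Call $\eta\in\R$ {\it generic} if $\eta\notin h(\Z^2)$. For generic $\eta$, consider the strip
$$\Sigma_j(\eta)=\{z\in\Z^2\mid h(z+\alpha_j)<\eta<h(z+\beta_j)\}.$$
Its width is $h(\beta_j-\alpha_j)$. So it has exactly one point on each {\it diagonal} $\{r\alpha_j+s\beta_j\mid r,s\in\Z,\ r+s=m\}$, $m\in\Z$. If $z\in\Sigma_j(\eta)$, then the point on the next diagonal is
\begin{equation}\label{eq:next}
z+\alpha_j\ \text{ if }h(z+\alpha_j+\beta_j)>\eta,\qquad z+\beta_j\ \text{ if }h(z+\alpha_j+\beta_j)<\eta.
\end{equation}
Thus $\Sigma_j(\eta)$ is a bi-infinite path along which $v$ increases. Label its steps by $a_j$ and $b_j$ accordingly. For $y,z\in\Sigma_j(\eta)$, let $[y,z]_\eta\in F$ be the label of the subpath from $y$ to $z$, where backward steps contribute inverse letters.

This element does not depend on $j$. Indeed, $\Sigma_j(\eta)\subseteq\Sigma_{j-1}(\eta)$ by \eqref{eq:recursion} and \eqref{eq:signs}. Suppose that $X_j=L$. A step labelled $a_j$ remains a step, labelled $a_{j-1}=a_j$. If a step labelled $b_j$ starts at $z$, then $h(z+\alpha_{j-1}+\beta_{j-1})=h(z+\beta_j)>\eta$. By \eqref{eq:next} it is replaced by two steps, labelled $a_{j-1}b_{j-1}=b_j$. The case $X_j=R$ is symmetric. The strips exhaust $\Z^2$ as $j\to-\infty$, so $[y,z]_\eta$ is defined for all $y,z\in\Z^2$.

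\begin{lem}\label{lem:brackets}
For generic $\eta$ and $w,y,z\in\Z^2$, the following hold.
\begin{enumerate}
\item $[w,y]_\eta[y,z]_\eta=[w,z]_\eta$. If $v(y)\leq v(z)$, then $[y,z]_\eta$ represents an element of $S$.
\item $[y+w,z+w]_{\eta+h(w)}=[y,z]_\eta$ and $\mu[y,z]_\eta\mu^{-1}=[Ay,Az]_{\eta/\theta}$.
\item Suppose that $v(y)\leq v(z)$. The function $\eta\mapsto[y,z]_\eta$ only changes when $\eta$ crosses the closed discrete set $\{h(q)\mid q\in\Z^2,\ v(y)<v(q)\leq v(z)\}$. For such a point $q$, the one-sided limits at $h(q)$ satisfy
$$[y,q]_{h(q)^-}=[y,q]_{h(q)^+}\,\lambda,\qquad [q,z]_{h(q)^-}=[q,z]_{h(q)^+}.$$
\end{enumerate}
\end{lem}
\begin{proof}
Item 1 is clear. Item 2 follows from $\Sigma_j(\eta)+w=\Sigma_j(\eta+h(w))$ and $A\Sigma_j(\eta)=\Sigma_{j+N}(\eta/\theta)$.

For 3, let $\eta$ vary in a bounded open interval, and fix $j$ such that $y,z\in\Sigma_j(\eta)$ throughout. The point of the path on a given diagonal changes only when $\eta$ crosses $h(q)$ for some $q$ on the next diagonal. For $\eta$ slightly smaller than $h(q)$, the path runs through
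$$q-\alpha_j-\beta_j,\quad q-\beta_j,\quad q,$$
with label $a_jb_j$. For $\eta$ slightly larger, the middle point is replaced by $q-\alpha_j$ and the label becomes $b_ja_j$. The middle point is neither $y$ nor $z$, because these stay in the strip. So the move affects the subpath from $y$ to $z$ exactly when $v(y)<v(q)\leq v(z)$. As $h$ is injective on $\Z^2$, no two moves happen at the same time. The formulas follow from $a_jb_j=b_ja_j\lambda$.
\end{proof}

\subsection{Moving the strip}

From now on we view the elements $[y,z]_\eta$ in $G$.

\begin{lem}\label{lem:sweep}
Let $\eta,\eta'$ be generic and let $z\in\Z^2$.
\begin{enumerate}
\item If $v(z)\geq0$ and $\eta'\leq\eta$, then $[0,z]_\eta\in[0,z']_{\eta'}\gen\mu$ for some $z'\in\Z^2$.
\item If $v(z)\leq0$ and $\eta'\geq\eta$, then $[z,0]_\eta\in\gen\mu[z',0]_{\eta'}$ for some $z'\in\Z^2$.
\end{enumerate}
\end{lem}
\begin{proof}
For $q\in\Z^2$ put $z_q=q+A^{-n}(z-q)$. Since $n>0$, the number $v(z_q)$ lies between $v(q)$ and $v(z)$. By item 2 of Lemma \ref{lem:brackets},
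$$\mu^{-n}[q,z]_{h(q)^\pm}\,\mu^n=[q,z_q]_{h(q)^\pm}.$$

We prove 1 by induction on the number of lattice points $q$ with $\eta'<h(q)<\eta$ and $0<v(q)\leq v(z)$. If there are none, then $[0,z]_\eta=[0,z]_{\eta'}$. Otherwise, let $q$ be the one with $h(q)$ largest. By item 3 of Lemma \ref{lem:brackets} and the relation $\lambda=\mu^n$,
$$[0,z]_\eta=[0,z]_{h(q)^+}=[0,q]_{h(q)^-}\,\mu^{-n}\,[q,z]_{h(q)^-}=[0,z_q]_{h(q)^-}\,\mu^{-n}.$$
Replace $z$ by $z_q$, and $\eta$ by a generic number slightly smaller than $h(q)$. The new rectangle is contained in the old one and does not contain $q$, so the induction hypothesis applies.

For 2 we count the lattice points $q$ with $\eta<h(q)<\eta'$ and $v(z)<v(q)\leq0$. If $q$ is the one with $h(q)$ smallest, then
$$[z,0]_\eta=[z,0]_{h(q)^-}=[z,q]_{h(q)^+}\,\mu^n\,[q,0]_{h(q)^+}=\mu^n\,[z_q,0]_{h(q)^+},$$
and we conclude in the same way.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:total}]
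Let $U^+\subseteq S$ be the set of elements $[y,z]_\eta$ with $v(y)\leq v(z)$. Put $U^-=(U^+)^{-1}$ and $U=U^+\cup U^-$. These sets are invariant under conjugation by $\mu^{\pm1}$. In particular $U\gen\mu=\gen\mu U$, and this set is closed under inversion.

We claim that $U^-U^+$ and $U^+U^-$ are contained in $U\gen\mu$. After translating, an element of $U^-U^+$ has the form $[0,y]_{\eta'}^{-1}[0,z]_\eta$ with $v(y),v(z)\geq0$. Replacing it by its inverse if necessary, we can assume that $\eta'\leq\eta$. By Lemma \ref{lem:sweep}, it lies in $[y,z']_{\eta'}\gen\mu$ for some $z'$. Similarly, an element of $U^+U^-$ is, up to inversion, of the form $[z,0]_\eta[y,0]_{\eta'}^{-1}$ with $v(y),v(z)\leq0$ and $\eta'\geq\eta$. It lies in $\gen\mu[z',y]_{\eta'}$ for some $z'$. This proves the claim.

The set $U^+$ contains $a$ and $b$, since both labels occur along $\Sigma_0(\eta)$. So every $g\in G$ can be written as $u_1\cdots u_m\mu^k$ with $u_i\in U$. Choose $m$ minimal. By the claim, the $u_i$ all lie in $U^+$ or all lie in $U^-$. Hence $g\in S\cup S^{-1}$.
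\end{proof}

\section{Actions on the line and positive cones}\label{sec:line}

By Lemma \ref{lem:symmetries} we may continue to assume that $n>0$. We keep the notation $G$ and $S$.

\subsection{Coherent fixed points}

Fix a minimal action of $G$ on $\R$ and a point $x\in\Fix(\mu)$. Neither $a$ nor $b$ fixes $x$. Indeed, if $a$ fixes $x$, then so does $\mu a\mu^{-1}=W(a)$. This is a positive word that involves $b$, so $b$ must fix $x$ too, and $x$ is a global fixed point. The argument for $b$ is the same.

\begin{defi}
A point $x\in\Fix(\mu)$ is {\it coherent} if $ax$ and $bx$ lie on the same side of $x$. It is {\it positive} if $ax>x$ and $bx>x$.
\end{defi}

\begin{lem}\label{lem:pattern}
Let $x$ be a positive fixed point of $\mu$. Then $gx=x$ if $g\in\gen\mu$, $gx>x$ if $g\in S\setminus\gen\mu$, and $gx<x$ if $g\notin S$.
\end{lem}
\begin{proof}
Each $s\in\{a,b,\mu,\mu^{-1}\}$ satisfies $sx\geq x$, with strict inequality for $a$ and $b$. So any word in these letters that involves $a$ or $b$ moves $x$ to the right. If $g\notin S$, then $g^{-1}\in S\setminus\gen\mu$ by Proposition \ref{prop:total}.
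\end{proof}

\begin{lem}\label{lem:repel}
Let $I$ be a component of $\R\setminus\Fix(\mu)$ and let $x$ be an endpoint of $I$. If $x$ is coherent, then $\mu$ moves the points of $I$ away from $x$. Otherwise it moves them towards $x$.
\end{lem}
\begin{proof}
Suppose that $x$ is coherent. After reversing the orientation if necessary, $x$ is positive. It is enough to find one point of $I$ that is moved away from $x$. By minimality, $gx\in I$ for some $g\in G$.

Assume first that $I$ lies to the right of $x$, so that $g\in S\setminus\gen\mu$. Replace $g$ by $\mu^kg$ with $k$ large, and move all the letters $\mu^{\pm1}$ to the right. We get $gx=wx\in I$ for a non-empty positive word $w$ in $a,b$. Let $c$ be the letter fixed by $X_1$. Both $W(a)$ and $W(b)$ begin with $c$, so after increasing $k$ we can assume that $w$ begins with $c$. Then $x<cx\leq wx$, and thus $cx\in I$. Write $W(c)=cu$, where $u$ is a non-empty positive word. Then
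$$\mu cx=W(c)x=cux>cx.$$

Assume now that $I$ lies to the left of $x$. In the same way we find a non-empty positive word $w$ with $w^{-1}x\in I$. Let $c$ be its last letter. Then $w^{-1}x\leq c^{-1}x<x$, and thus $c^{-1}x\in I$. Both $L$ and $R$ preserve the last letter of a positive word, so $W(c)=uc$ with $u$ a non-empty positive word. Then
$$\mu c^{-1}x=c^{-1}u^{-1}x<c^{-1}x.$$

Finally, suppose that $x$ is not coherent. Since $\lambda=\mu^n$ fixes $x$, the elements $a^{-1}$ and $b\lambda^{-1}$ move $x$ in the same direction. So $x$ is coherent for the action of $G_{W^*,n}$ given by item 3 of Lemma \ref{lem:symmetries}. By the case already treated, $\mu^{-1}$ moves the points of $I$ away from $x$.
\end{proof}

\begin{lem}\label{lem:coherent}
In every minimal action of $G$ on $\R$, the element $\mu$ has infinitely many coherent fixed points.
\end{lem}
\begin{proof}
The germ of $\mu$ at $+\infty$ is not trivial. Otherwise the group of germs of $G$ would be abelian, hence finite, and hence trivial because germs have no torsion. The generators of $G$ would then have a common fixed point.

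Together with Proposition \ref{prop:fixed}, this shows that $\R\setminus\Fix(\mu)$ has infinitely many components, all of them bounded. On each component, $\mu$ moves points away from one of the two endpoints. That endpoint is coherent by Lemma \ref{lem:repel}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:line}]
The action $\sigma$ is semi-conjugate to a minimal action $\sigma'$. By Lemma \ref{lem:coherent}, after reversing orientations if necessary, $\mu$ has a positive fixed point in each of $\sigma'$ and $\rho$. By Lemmas \ref{lem:pattern} and \ref{lem:orbit}, $\sigma'$ and $\rho$ are conjugate.
\end{proof}

Note that $\rho$ is faithful. Its kernel lies in $\gen\mu$ by Lemma \ref{lem:pattern}, and $\rho(\mu)$ is not the identity, so it has infinite order.

\begin{lem}\label{lem:tau}
The centralizer of $\rho(G)$ in $\Homeo_+(\R)$ is generated by a homeomorphism $\tau$ with $\tau x>x$ for all $x$.
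\end{lem}
\begin{proof}
By Lemma \ref{lem:coherent} there are two distinct coherent points that $a$ moves in the same direction. By Lemmas \ref{lem:pattern} and \ref{lem:orbit}, an element of the centralizer sends one to the other. Now apply Lemma \ref{lem:centralizer}.
\end{proof}

\subsection{The Prieto property}

Let $G$ act on $\R$ through $\rho$. Orient the line so that $\mu$ has a positive fixed point $x_0$.

\begin{proof}[Proof of Theorem \ref{thm:cones}]
The sets in the statement are clearly positive cones. Conversely, let $P$ be a positive cone and let $\phi$ be a semi-conjugacy from its dynamical realization to $\rho$. Put $x=\phi(0)$. Let $\varepsilon=1$ if $\phi$ is non-decreasing and $\varepsilon=-1$ otherwise. Then $\varepsilon(gx-x)\geq0$ for $g\in P$, and $\varepsilon(gx-x)\leq0$ for $g\in P^{-1}$. So $P$ has the required form.

To see that $P$ is coarsely connected, consider
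$$H=\{g\in G\mid\varepsilon(gx_0-x)>0\}.$$
Let $g,g'\in H$. By Proposition \ref{prop:total} we can assume that $g'=gs_1\cdots s_m$ with $s_i\in\{a,b,\mu,\mu^{-1}\}$. The sequence $gs_1\cdots s_ix_0$ is non-decreasing in $i$, so all its terms lie between $gx_0$ and $g'x_0$. Hence the path $gs_1\cdots s_i$ stays in $H$, and $H$ is connected in the Cayley graph for the generators $a,b,\mu$.

By minimality there are $s,s'\in G$ with $\varepsilon(sx_0-x)>0$ and $\varepsilon(s'x-x_0)>0$. Then $Ps\subseteq H$ and $Hs'\subseteq P$. Thus $P$ is at finite Hausdorff distance from $H$, and so it is coarsely connected.
\end{proof}

We can also describe the space of left-orders, where a basic neighbourhood of $P$ consists of the cones that contain a given finite subset of $P$. As in \cite{AABR}, a cone is {\it regular} if it is the image in $G$ of a regular language.

\begin{cor}
The space of left-orders of $G_{W,n}$ is a Cantor set in which the regular positive cones are dense. No positive cone is finitely generated as a semigroup.
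\end{cor}
\begin{proof}
Let $P$ be a cone with parameters $(x,\varepsilon)$ and let $E\subseteq P$ be finite. If $x$ has a non-trivial stabilizer, its generator moves the two sides of $x$ in opposite directions, by Theorem \ref{thm:fenley}. So in all cases there is an open interval $J$ with endpoint $x$ such that $\varepsilon(gy-y)>0$ for all $g\in E$ and $y\in J$. Every cone with parameters $(y,\varepsilon)$, $y\in J$, contains $E$.

All but countably many $y\in J$ have trivial stabilizer. By Lemmas \ref{lem:orbit} and \ref{lem:tau}, two such points give the same cone only if they lie in the same $\tau$-orbit. Hence $P$ is not isolated, and in particular it is not finitely generated.

We may also take $y\in J$ in the orbit of $x_0$. The corresponding cones are, up to inversion, conjugate to $(S\setminus\gen\mu)\cup\{\mu^{\delta k}\mid k\geq1\}$ with $\delta=\pm1$. These are regular, because $S\setminus\gen\mu$ is the image of the set of words in $a,b,\mu,\mu^{-1}$ that involve $a$ or $b$.
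\end{proof}

\section{Actions on the circle}\label{sec:circle}

We first prove a statement valid for all monodromies.

\begin{prop}\label{prop:circle}
Let $\sigma$ be a minimal action of $G_{W,n}$ on the circle. Suppose that the induced action of $\Gamma_W$ lifts to the line. Then $\sigma$ is conjugate to some $\rho_{K,m}$.
\end{prop}
\begin{proof}
We can assume that $n>0$. Let $\tilde\sigma$ be the lifted action of $\Gamma_W$, and let $\zeta$ generate the deck group. Then $\tilde\sigma(\lambda)=\tilde\sigma(\mu)^n\zeta^e$ for some $e\in\Z$. The integer $e$ need not vanish, but $\zeta$ commutes with $\tilde\sigma$, so
$$\tilde\sigma(\lambda f\lambda^{-1})=\tilde\sigma(W^n(f))\qquad\text{for all }f\in F.$$
These are the defining relations of $H=G_{W^n,1}$ as a quotient of $F$. Hence $\tilde\sigma|_F$ is an action of $H$. For the same reason, so is $\rho|_F$.

We check that both actions of $H$ are minimal. The group generated by $\tilde\sigma(\Gamma_W)$ and $\zeta$ acts minimally on $\R$ and normalizes $\tilde\sigma(F)$. So the fixed set of $\tilde\sigma(F)$ is empty or is all of $\R$. In the second case $\sigma$ would factor through $\Z/n\Z$, which is impossible. Therefore $\tilde\sigma(F)$ has a unique minimal set. This set is preserved by the normalizer, so it is $\R$. The same argument applies to $\rho(F)$, which is normal in $\rho(G_{W,n})$.

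Now apply Theorem \ref{thm:line} to $H$. A semi-conjugacy between minimal actions is a conjugacy. So after conjugating $\tilde\sigma$ and $\zeta$ by a homeomorphism of $\R$, we have $\tilde\sigma|_F=\rho|_F$.

Let $Z$ be the centralizer of $\rho(F)$ in $\Homeo_+(\R)$. By Lemma \ref{lem:centralizer} it is cyclic and acts freely, and it contains $\tau$. The group $\rho(G_{W,n})$ normalizes $Z$. It cannot invert a generator of $Z$, because it preserves the orientation. So it centralizes $Z$, and $Z=\gen\tau$.

Both $\zeta$ and $\rho(\mu)^{-1}\tilde\sigma(\mu)$ belong to $Z$. Thus $\gen\zeta=\gen{\tau^K}$ and $\tilde\sigma(\mu)=\rho(\mu)\tau^m$ for some $K\geq1$ and $m\in\Z$. Finally, $\tilde\sigma(\lambda)=\rho(\mu)^n$ gives $\tau^{mn}=\zeta^{-e}$, so $K$ divides $mn$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:circle}]
An action on the circle without finite orbits is semi-conjugate to a minimal one, and an action lifts to the line if its integral Euler class vanishes (see \cite{Ghys01}). Here $\Gamma_{RL}$ is a knot group, so $H^2(\Gamma_{RL};\Z)=0$. Hence Proposition \ref{prop:circle} applies to every minimal action.
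\end{proof}

\paragraph{Application to pseudo-Anosov flows.}
Let $M$ be a closed orientable hyperbolic $3$-manifold. We use the following results.
\begin{enumerate}
\item[(i)] For a pseudo-Anosov flow on $M$ with singular orbits, $\pi_1(M)$ acts on the orbit space $\mathcal O\cong\R^2$ and on its ideal circle $\partial\mathcal O$, preserving the orientation. The action on $\partial\mathcal O$ is minimal, and its conjugacy class determines the flow up to orbit equivalence \cite{BBM}.
\item[(ii)] Such a flow is transitive \cite{BBM}. Every equivariant homeomorphism of $\partial\mathcal O$ extends to an equivariant homeomorphism of $\mathcal O\cup\partial\mathcal O$. The points of $\mathcal O$ that are the unique fixed point in $\mathcal O$ of some element of $\pi_1(M)$ are dense \cite{BFM}.
\item[(iii)] Every co-oriented $\R$-covered foliation of $M$ has a transverse pseudo-Anosov flow that is regulating, meaning that in the universal cover each orbit meets each leaf \cite{Th97,Cal00,Fen02}.
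\end{enumerate}

\begin{proof}[Proof of Corollary \ref{cor:flows}]
By \cite{Yu}, the manifold has exactly one Anosov flow. Consider a flow with singular orbits. By (i) and Proposition \ref{prop:circle}, its action on $\partial\mathcal O$ is conjugate to some $\rho_{K,m}$. Then $\tau$ induces an equivariant homeomorphism of $\partial\mathcal O$ of order $K$. By (ii), its extension fixes a dense subset of $\mathcal O$, so $K=1$. Hence the action is $\rho_{1,0}$, and by (i) there is at most one flow with singular orbits.

On the other hand, apply (iii) to the weak stable foliation of the Anosov flow. The elements represented by closed orbits of the regulating flow have no fixed points under $\rho$, while those represented by closed orbits of the Anosov flow do. By Theorem \ref{thm:line}, having a fixed point under $\rho$ is invariant under automorphisms of the group. So the two flows are not orbit equivalent.
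\end{proof}

\section{The Hucha property and finite index subgroups}\label{sec:hucha}

\begin{proof}[Proof of Proposition \ref{prop:hucha}]
Consider the left-orderable group
$$G=\gen{a,b,z\mid aza^{-1}=z^{-1},\ bzb^{-1}=z}=\Z\rtimes F,$$
and the projection $\pi\colon G\to F$. The centralizer of $z$ has index two and is isomorphic to $\Z\times F_3$. The lexicographic order in which the factor $\Z$ dominates has a coarsely connected positive cone, so this subgroup is not Hucha.

Let $P$ be a positive cone of $G$, and consider its dynamical realization. The element $z$ is conjugate to its inverse, so it has a fixed point. The closed set $\Fix(z)$ is $G$-invariant, hence unbounded in both directions, and $G$ acts on it through $F$. Let $p$ be the largest point of $\Fix(z)$ with $p\leq0$. Then $gp$ is the largest point of $\Fix(z)$ with $gp\leq g0$, and therefore
$$\{g\in G\mid gp>p\}\subseteq P\subseteq\{g\in G\mid gp\geq p\}.$$
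By ordering the stabilizer of $p$ in $F$, we obtain a positive cone $Q$ of $F$ that satisfies the analogous inclusions. Choose $s\in F$ with $sp>p$. Then $\pi(P)s\subseteq Q$ and $Qs\subseteq\pi(P)$, so $\pi(P)$ is at finite Hausdorff distance from $Q$. No positive cone of $F$ is coarsely connected \cite[Corollary 1.2]{AABR}. Hence $\pi(P)$ is not coarsely connected, and neither is $P$, because $\pi$ is Lipschitz. Thus $G$ is Hucha.
\end{proof}

\end{document}
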